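\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{ass}[thm]{Assumption}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\ddc}{dd^c}
\newcommand{\tg}{\tilde g}
\newcommand{\tom}{\tilde\omega}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Eigenvalues on Calabi--Yau manifolds]{The eigenvalues of the
Laplacian on K3 surfaces and other Calabi--Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We follow the Laplace eigenvalues of a Ricci-flat K\"ahler metric as it
degenerates to a flat orbifold, and we show that no real-analytic
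eigenvalue branch escapes to infinity. We deduce that almost every
Ricci-flat metric on the K3 manifold has simple spectrum. The same holds
for quartic surfaces, and for a deformation family of Calabi--Yau
manifolds with holonomy $SU(n)$ for each $n\geq 3$. Consequently, closed
Ricci-flat manifolds with simple spectrum exist exactly in the dimensions
four and higher.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the multiplicities in the Laplace spectrum of a
Calabi--Yau metric. By Uhlenbeck's theorem \cite{Uhl}, a generic Riemannian
metric has simple spectrum. Ricci-flat metrics, however, come in
finite-dimensional families and admit no local perturbations, and it has
been an open question whether the generic member of such a family has
simple spectrum. We approach the question through a singular limit. Let
$O=T/\Gamma$ be one of the flat K\"ahler orbifolds of complex dimension
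$n\geq2$ described in \S\ref{SecProblem}, and let $X$ be its crepant
resolution. For $n=2$, the orbifold is $T/\{\pm1\}$ and $X$ is a Kummer K3
surface. For small $t>0$, let $g_t$ be the Ricci-flat K\"ahler metric on $X$
in which the exceptional spheres have radius proportional to $t$. Its
eigenvalues can be arranged into real-analytic functions of $t$.

\begin{thm}\label{Main}
As $t$ tends to $0$, every real-analytic eigenvalue branch $E_t$ of
$(X,g_t)$ tends to an eigenvalue of $O$.
\end{thm}

That the $k$th smallest eigenvalue converges, for each fixed $k$, is a
special case of a theorem of Cheeger and Colding \cite{CC}. This controls
only finitely many eigenvalues for each $t$. An analytic branch can cross
infinitely many others, and the danger is that it follows the modes of the
exceptional spheres, whose energy is of order $t^{-2}$.

The idea of tracking branches in this way, and of using their convergence
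to pull simplicity back from a singular limit, is taken from the work of
Hillairet and Judge on planar domains with a shrinking slit \cite{HJslit}.
It has antecedents in the study of pinched hyperbolic surfaces
\cite{Wol,Jud}, and related arguments give generic simplicity for polygons,
triangles and ellipses \cite{HJpoly,HJtri,HJell}. For Calabi--Yau metrics,
the earlier evidence known to us is numerical. Braun, Brelidze, Douglas and
Ovrut \cite{BBDO} saw no multiplicities among the low eigenvalues of a
quotient of Schoen's threefold. Random matrix statistics were observed in
\cite{AAC}, and eigenvalue crossings in symmetric families were studied in
\cite{AR}. We know of no closed Ricci-flat manifold whose spectrum had been
proved simple.

As in \cite{HJslit}, we bound $\partial_t\log E_t$ in three rounds,
obtaining first that $t^2E_t$ is bounded, then that it decays like a power
of $t$, and finally that $E_t$ converges. The two problems are closely
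parallel. Near an exceptional sphere, $g_t$ is modeled on the
Eguchi--Hanson metric. In the coordinate $x$ defined by $|z|^2=t^2\sinh x$,
the variation of this metric carries the same weight $\cosh^{-2}x$ that
appears in elliptical coordinates about a slit. On the other hand, $g_t$ is
not explicit and variables do not separate. In place of the convexity of
Mathieu functions we use Bochner's formula, which is exact because $g_t$ is
Ricci-flat, together with a radial inequality of Hardy type.

Theorem \ref{Main} settles the question of generic simplicity for K3
surfaces. The meaning of `almost every' is explained in
\S\ref{SecModuli}.

\begin{thm}\label{K3}
Almost every Ricci-flat metric on the K3 manifold has simple Laplace
spectrum. For each integer $a\geq1$, the same is true of the Ricci-flat
metric in the class $c_1(L)$ on almost every primitively polarized K3
surface $(S,L)$ of degree $4a$. In particular, it is true for almost every
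smooth quartic surface in $\mathbb{P}^3$.
\end{thm}

When $n\geq3$ the orbifold $O$ always has double eigenvalues. We separate
them by computing the term of order $t^4$ in $E_t$.

\begin{thm}\label{CY}
For each $n\geq3$ there is a simply connected Calabi--Yau $n$-fold with
holonomy $SU(n)$ such that almost every metric in its component of the
moduli space of Ricci-flat K\"ahler metrics has simple Laplace spectrum.
\end{thm}

\begin{coro}\label{Dimensions}
There is a closed Ricci-flat manifold of dimension $d\geq1$ with simple
Laplace spectrum if and only if $d\geq4$.
\end{coro}

For $n=3$ the manifold in Theorem \ref{CY} belongs to Schoen's family, with
$h^{1,1}=h^{2,1}=19$; see \cite{DW}. The method needs a flat orbifold at the
boundary of the family. It says nothing about the quintic threefold, or
about polarized K3 surfaces of degree $2$ modulo $4$.

The paper is arranged as follows. In \S\ref{SecProblem} we construct $X$ and
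$g_t$. In \S\ref{SecBounded} we take limits of eigenfunctions of bounded
energy. In \S\ref{SecVariation} we localize the derivative of a branch near
the exceptional set, and in \S\ref{SecRadial} we bound the energy that can
lie there. Theorem \ref{Main} is proved in \S\ref{SecLimits}. The term of
order $t^4$ is found in \S\ref{SecCorrection}, and the results on
simplicity are proved in \S\ref{SecSimple}. Appendix \ref{AppGluing}
contains the gluing estimates.

\section{The eigenvalue problem on a resolved orbifold}\label{SecProblem}

Laplacians are nonnegative. We write $\ddc=\frac i2\partial\bar\partial$, so
that the Euclidean K\"ahler form is $\omega_0=\ddc|z|^2$. The letter $C$
denotes constants that do not depend on $t$.

\subsection{The orbifolds}

Let $T=\C^n/\Lambda$, with its Euclidean metric $g_0$. If $n=2$, the lattice
$\Lambda$ is arbitrary. If $n\geq3$, we take $T=T_1\times\cdots\times T_n$
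with $T_j=\C/\Lambda_j$, and we fix a point $c_j\in T_j$ of order two for
$2\leq j\leq n-1$. Set $c_1=c_n=0$. For $1\leq j\leq n-1$, let $\alpha_j$ be
the involution
\[ (z_j,z_{j+1})\longmapsto (c_j-z_j,\,-z_{j+1}) \]
that leaves the other variables alone. The $\alpha_j$ commute and generate
a group $\Gamma\cong(\Z/2)^{n-1}$. Let $O=T/\Gamma$.

The fixed set $\Sigma_j$ of $\alpha_j$ consists of sixteen parallel subtori
of complex codimension two. Let $r_j$ be the distance to $\Sigma_j$, a
$\Gamma$-invariant function of $(z_j,z_{j+1})$, and let
$\Sigma=\bigcup_j\Sigma_j$. A product of distinct generators that contains
both $\alpha_{j-1}$ and $\alpha_j$ translates $z_j$ by $c_j$, and so it has
no fixed point. In particular $\Sigma_{j-1}\cap\Sigma_j=\emptyset$. In any
other product the factors act on disjoint pairs of variables. Therefore $O$
is locally of the form $(\C^2/\pm1)^p\times\C^{n-2p}$. Replacing each factor
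$\C^2/\pm1$ by its blow-up $Y=T^*\mathbb{P}^1$ gives a compact complex
manifold $X$. We identify the complement $X^\circ$ of the exceptional
divisor with $(T\setminus\Sigma)/\Gamma$, and we regard functions on $X$ as
$\Gamma$-invariant functions on $T\setminus\Sigma$.

The form $\Omega=dz_1\wedge\cdots\wedge dz_n$ extends to a holomorphic form
on $X$ without zeros. Hence Lebesgue measure $dm=\omega_0^n/n!$ is a smooth
volume form on $X$.

\begin{lem}\label{Holonomy}
The manifold $X$ is simply connected, and every Ricci-flat K\"ahler metric
on it has holonomy $SU(n)$.
\end{lem}

\begin{proof}
The group $\pi_1(X^\circ)$ consists of the lifts to $\C^n$ of the elements
of $\Gamma$, and it maps onto $\pi_1(X)$. It is generated by those lifts of
the $\alpha_j$ that have fixed points, since two such lifts of $\alpha_j$
can differ by any lattice vector in the variables $(z_j,z_{j+1})$. These
generators are represented by small loops around the exceptional divisor,
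which are contractible in $X$.

By Hartogs' theorem, a holomorphic form on $X$ comes from a constant
$\Gamma$-invariant form on $T$. Such forms exist only in degrees $0$ and
$n$. The claim now follows from the decomposition theorem \cite{Bea}.
\end{proof}

\subsection{The Eguchi--Hanson metric}

On $\C^2\setminus\{0\}$ put
\[ s=|z|^2,\qquad R=\sqrt{s^2+t^4},\qquad
   F_t(s)=R-t^2\sinh^{-1}(t^2/s). \]
The form $\ddc F_t$ descends to $\C^2/\pm1$ and extends to a real-analytic
K\"ahler form on $Y$ \cite{EH}. The resulting metric $g^Y_t$ is
asymptotically locally Euclidean, and the dilation $z\mapsto z/t$ is an
isometry from $g_t^Y$ to $t^2g_1^Y$. Let $L$ be the complex line through
$z$. Since $F_t'=R/s$ and $(sF_t')'=s/R$, we have
\begin{equation}\label{EHmetric}
  g_t^Y~=~\frac sR\, g_0|_{L}~+~\frac Rs\, g_0|_{L^\perp}.
\end{equation}
In particular, its volume form is Euclidean. With $s=t^2\sinh x$, we have
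$R=t^2\cosh x$, and differentiating (\ref{EHmetric}) gives
\begin{equation}\label{EHdot}
  t\,\partial_tg^Y_t~=~\frac{2}{\cosh^2x}
  \left(g^Y_t|_{L^\perp}-g^Y_t|_{L}\right).
\end{equation}
For $s$ bounded away from zero, $F_t(s)$ is analytic in $t^4$, and
\begin{equation}\label{EHtail}
  F_t(s)~=~s-\frac{t^4}{2s}+O(t^8).
\end{equation}

\subsection{The Ricci-flat metrics}

Choose $r_0>0$ so that each set $\{r_j\leq3r_0\}$ is a union of sixteen
disjoint embedded tubes, and so that the sets for consecutive $j$ are
disjoint. Let $\chi$ be a smooth function with values in $[0,1]$, equal to
$1$ on $[0,r_0]$ and to $0$ on $[2r_0,\infty)$. Define
\[ \tom_t~=~\omega_0+\sum_j \ddc\Big(\chi(r_j)\big(F_t(r_j^2)-r_j^2\big)\Big). \]
At each point, the terms that are not zero involve disjoint pairs of
variables. Thus, for small $t$, this form defines a K\"ahler metric $\tg_t$
on $X$ that is locally a product. Its factor in the variables
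$(z_j,z_{j+1})$ is $g_t^Y$ where $r_j\leq r_0$, and is $g_0+O(t^4)$ where
$r_0\leq r_j\leq2r_0$. The remaining factor is flat.

\begin{prop}\label{Gluing}
There exists $t_0>0$ such that for $0<t\leq t_0$ there is a K\"ahler form
$\omega_t=\tom_t+\ddc\varphi_t$ for which $\omega_t^n$ is a constant multiple
of $\omega_0^n$. The associated Ricci-flat metric $g_t$ is a real-analytic
function of $t$ with values in $C^0(X)$. With norms taken with respect to
$\tg_t$,
\[ |g_t-\tg_t|\leq Ct^3,\qquad
   |t\,\partial_t(g_t-\tg_t)|\leq Ct^2,\qquad
   \|g_t-\tg_t\|_{L^2}\leq Ct^4. \]
The diameter of $g_t$ is bounded, and its volume is bounded away from zero.
\end{prop}

For $n=2$ this is the Kummer construction, and many estimates for
$g_t-\tg_t$ are available \cite{Kob,Joy,Don,Lye,FXY}. Because we need the
derivative in $t$, and also the case $n>2$, we give a proof in Appendix
\ref{AppGluing}.

\subsection{The eigenvalue problem}

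The Riemannian measure of $g_t$ is a constant multiple of $dm$. The
eigenvalues of $(X,g_t)$ are therefore those of the form $q_t$ with respect
to $N$, where
\[ q_t(u,v)=\int_X g_t^{-1}(du,dv)\,dm,\qquad N(u,v)=\int_X uv\,dm. \]
We write $\|u\|^2=N(u,u)$ and call $u$ \emph{normalized} if $\|u\|=1$. The
eigenfunctions of $O$ are the $\Gamma$-invariant eigenfunctions of $T$.

The following consequence of standard heat kernel bounds will be applied to
both $g_t$ and $\tg_t$.

\begin{lem}\label{Heat}
Let $M$ be a closed connected manifold with $\mathrm{Ric}\geq-1$, diameter
at most $D$ and volume at least $1/D$. There is a constant $C$, depending
only on $D$ and $\dim M$, such that
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item $\sup|d\varphi|\leq C\sup|\Delta\varphi|$ for all $\varphi\in C^2(M)$;
\item $\sup|u|+\sup|du|\leq Ce^{E}\|u\|_{L^2}$ whenever $\Delta u=Eu$.
\end{enumerate}
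\end{lem}

\begin{proof}
Under these hypotheses the first positive eigenvalue is at least $1/C$
\cite{LY80}, and $\sup|e^{-\Delta/2}f|\leq C\|f\|_{L^2}$ \cite{LY86}.
Moreover $\sup|d\,e^{-\tau\Delta}f|\leq C\tau^{-1/2}\sup|f|$ for
$0<\tau\leq1$ \cite[\S4.7]{BGL}. The last two bounds give
$\sup|d\,e^{-\Delta}f|\leq C\|f\|_{L^2}$, and (b) follows. For (a), we may
suppose that $\varphi$ has mean zero, so that
$\|\varphi\|_{L^2}\leq C\sup|\Delta\varphi|$. Now differentiate the identity
$\varphi=e^{-\Delta}\varphi+\int_0^1e^{-\tau\Delta}\Delta\varphi\,d\tau$.
\end{proof}

\section{Limits of eigenfunctions of bounded energy}\label{SecBounded}

\begin{thm}\label{Compactness}
Let $t_i\to0$, and let $u_i$ be a normalized eigenfunction of $g_{t_i}$ whose
eigenvalue $E_i$ tends to a finite limit $E_0$. Then $|u_i|$ and
$|du_i|_{g_{t_i}}$ are uniformly bounded. A subsequence of $u_i$ converges in
$L^2(dm)$ to a normalized eigenfunction $u$ of $O$ with eigenvalue $E_0$, and
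along it $du_i\to du$ in $L^2$ on compact subsets of $X^\circ$.
\end{thm}

\begin{proof}
The uniform bounds are given by Lemma \ref{Heat}(b). On compact subsets of
$X^\circ$, the metrics $g_{t_i}$ converge uniformly to $g_0$. So, along a
subsequence, $u_i$ converges locally uniformly on $X^\circ$ to a bounded
function $u$, and $du_i\to du$ weakly in $L^2_{\rm loc}$. By dominated
convergence $u_i\to u$ in $L^2(dm)$. Passing to the limit in the weak form
of the equation, we see that $\Delta_{g_0}u=E_0u$ on $T\setminus\Sigma$. Since
$u$ is bounded and $\Sigma$ has real codimension four, the equation holds on
all of $T$.

If $\zeta\in C_c^\infty(X^\circ)$, then
\[ \int\zeta^2|du_i|_{g_{t_i}}^2\,dm~=~E_i\int\zeta^2u_i^2\,dm
   -2\int\zeta u_i\,g_{t_i}^{-1}(d\zeta,du_i)\,dm. \]
The right side converges to the corresponding expression for $u$, which
equals $\int\zeta^2|du|^2_{g_0}\,dm$. Hence the weak convergence of $du_i$
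is strong on compact sets.
\end{proof}

\section{Analyticity, the variational formula, and localization}
\label{SecVariation}

By Proposition \ref{Gluing}, the forms $q_t$ are a real-analytic family of
closed forms with the common domain $H^1(X)$, which embeds compactly in
$L^2(dm)$. Theorem VII.3.9 and Remark VII.4.22 of \cite{Kato} give the
following.

\begin{prop}\label{Analytic}
There is a sequence of real-analytic paths $t\mapsto(u_{k,t},E_{k,t})$,
defined on $(0,t_0]$, such that for each $t$ the $u_{k,t}$ form an
orthonormal basis of $L^2(dm)$ and $u_{k,t}$ is an eigenfunction of $g_t$
with eigenvalue $E_{k,t}$.
\end{prop}

We call these paths \emph{eigenbranches}. Fix one, drop the index $k$, and
suppose that it is not the branch of constant functions, so that $E_t>0$.
A dot denotes $\partial_t$.

Let $y_j$ equal $t^2/r_j^2$ where $r_j\leq r_0$, and zero elsewhere. Define
\[ y=\max_j y_j,\qquad \kappa=\frac{y^2}{1+y^2},\qquad
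   \mu(t)=\frac1{E_t}\int_X\kappa\,|du_t|^2_{g_t}\,dm. \]
Then $0\leq\mu\leq1$. The number $\mu(t)$ measures the share of the energy
of $u_t$ that lies within distance of order $t$ of the exceptional divisor.

\begin{prop}\label{Variation}
We have $|t\dot E_t|\leq(2\mu(t)+Ct^2)\,E_t$.
\end{prop}

\begin{proof}
Since $N$ does not depend on $t$, first order perturbation theory gives
\[ \dot E_t~=~\dot q_t(u_t,u_t)~=~-\int_X\dot g_t(\nabla u_t,\nabla u_t)\,dm, \]
where $\nabla$ is the gradient of $g_t$. The tensor $t\,\partial_t\tg_t$ is
block diagonal for the local product structure. Where $r_j\leq r_0$, the
$j$th block has operator norm $2\cosh^{-2}x=2y_j^2/(1+y_j^2)$ by
(\ref{EHdot}). Where $r_0\leq r_j\leq2r_0$ it is $O(t^4)$. Together with
Proposition \ref{Gluing}, this shows that
$|t\dot g_t(v,v)|\leq(2\kappa+Ct^2)\,g_t(v,v)$ for every tangent vector $v$.
Take $v=\nabla u_t$ and integrate.
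\end{proof}

\section{A radial estimate}\label{SecRadial}

The purpose of this section is to bound $\mu$ in terms of the rescaled
frequency
\[ h(t)~=~t\sqrt{E_t}. \]

\begin{prop}\label{NonConcentration}
There is a constant $A$ such that
\[ \mu(t)~\leq~\Phi\big(A\,(h(t)+t)\big),\qquad\text{where }
   \Phi(a)=\frac{a}{\sqrt{1+a^2}}. \]
\end{prop}

The proof rests on the following inequality.

\begin{lem}\label{Hardy}
If $f$ is a Lipschitz function on $X$, then
\[ \int_X yf^2\,dm~\leq~Ct\int_X|f|\,\big(|df|_{g_t}+|f|\big)\,dm. \]
\end{lem}

\begin{proof}[Proof of Proposition \ref{NonConcentration}]
Let $f=|du_t|_{g_t}$, so that $\|f\|^2=E_t$. Because $g_t$ is Ricci-flat,
Bochner's formula gives
\[ \int_X|df|_{g_t}^2\,dm~\leq~\int_X|\nabla^2u_t|_{g_t}^2\,dm
   ~=~\int_X(\Delta u_t)^2\,dm~=~E_t^2. \]
Let $d\nu$ be the probability measure $E_t^{-1}f^2\,dm$. By Lemma \ref{Hardy}
and the Cauchy--Schwarz inequality,
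\[ \int y\,d\nu~\leq~A\,t\,(\sqrt{E_t}+1)~=~A\,(h+t). \]
The function $\Phi$ is increasing and concave on $[0,\infty)$, and
$\kappa=\Phi(y)^2\leq\Phi(y)$. By Jensen's inequality,
$\mu=\int\kappa\,d\nu\leq\Phi(\int y\,d\nu)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Hardy}]
Since $y\leq\sum y_j$, it is enough to treat one $y_j$ on one of the tubes
in $T$. Use polar coordinates in the directions normal to $\Sigma_j$, with
$s=r_j^2$. Then $dm$ is the product of $s\,ds$ and a measure in the other
variables. Let $\hat f=\chi(r_j)f$. Along almost every normal ray,
\begin{equation}\label{Ray}
  \int_0^\infty\frac{t^2}{s}\,\hat f^2\,s\,ds
  ~=~-2t^2\int_0^\infty\hat f\,\partial_s\hat f~s\,ds.
\end{equation}
The vector $\partial_s$ lies in $L$ and has Euclidean length $1/(2\sqrt s)$.
By (\ref{EHmetric}), its length with respect to $\tg_t$ is
$1/(2\sqrt R)\leq1/(2t)$ where $r_j\leq r_0$. Its length is bounded where
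$r_0\leq r_j\leq2r_0$. Since $g_t$ and $\tg_t$ are uniformly equivalent,
$|\partial_s\hat f|\leq Ct^{-1}(|df|_{g_t}+|f|)$. Insert this into
(\ref{Ray}) and integrate over the other variables.
\end{proof}

\section{Convergence of analytic eigenbranches}\label{SecLimits}

We now prove Theorem \ref{Main}. Here the constants may depend on the
branch. Proposition \ref{Variation} implies that
\begin{equation}\label{LogH}
  t\,\partial_t\log h~\geq~1-\mu(t)-Ct^2.
\end{equation}

\begin{lem}\label{RoundOne}
The function $h$ is bounded on $(0,t_0]$.
\end{lem}

\begin{proof}
Since $\mu\leq1$, the function $\log h+Ct^2/2$ is nondecreasing by
(\ref{LogH}). It is therefore at most its value at $t_0$.
\end{proof}

\begin{lem}\label{RoundTwo}
There exists $\epsilon\in(0,1)$ such that $h(t)\leq Ct^\epsilon$.
\end{lem}

\begin{proof}
By Lemma \ref{RoundOne} and Proposition \ref{NonConcentration}, we have
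$\mu\leq1-\epsilon$ for some $\epsilon\in(0,1)$. Then (\ref{LogH}) shows that
$\log(t^{-\epsilon}h)+Ct^2/2$ is nondecreasing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
We may assume that $E_t>0$. Since $\Phi(a)\leq a$, Lemma \ref{RoundTwo} and
Proposition \ref{NonConcentration} give $\mu(t)\leq Ct^\epsilon$. By
Proposition \ref{Variation},
\[ |\partial_t\log E_t|~\leq~Ct^{\epsilon-1}. \]
The right side is integrable, so $E_t$ has a finite limit. By Theorem
\ref{Compactness}, the limit is an eigenvalue of $O$.
\end{proof}

\section{The first correction to an eigenvalue}\label{SecCorrection}

This section is not needed for Theorem \ref{K3}.

\subsection{A general formula}

Let $J$ be the complex structure of $T$. The symmetric tensor associated
with $\ddc\varphi$ is
\[ H(\varphi)(v,v')~=~\tfrac14\big(\nabla^2\varphi(v,v')
   +\nabla^2\varphi(Jv,Jv')\big). \]
Consider the four-torus with coordinates $(z_j,z_{j+1})$. Let $V_j$ be its
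volume, and let $G_j$ be the solution with mean zero of
\begin{equation}\label{Green}
  -\Delta G_j~=~2\pi^2\Big(\sum_p\delta_p-\frac{16}{V_j}\Big),
\end{equation}
where $p$ runs over the sixteen fixed points of $\alpha_j$. We regard $G_j$
as a function on $T$. The constant in (\ref{Green}) is such that
$G_j+1/(2r_j^2)$ is smooth near $\Sigma_j$. Put $G=\sum_jG_j$. The next lemma
is proved in Appendix \ref{AppGluing}.

\begin{lem}\label{MetricLimit}
As $t\to0$, the tensor $t^{-4}(g_t-g_0)$ converges to $H(G)$ weakly in $L^2$
on each compact subset of $X^\circ$.
\end{lem}

If $w$ is smooth and $\Gamma$-invariant on $T$, then its gradient
$\nabla_jw$ in the variables $(z_j,z_{j+1})$ vanishes on $\Sigma_j$. Thus
\begin{equation}\label{Vanish}
  |\nabla_jw|_{g_0}~\leq~Cr_j.
\end{equation}
Since $H(G_j)=O(r_j^{-4})$ involves only these variables, the integral
\[ B(u,w)~=~-\int_{X^\circ}H(G)(\nabla u,\nabla w)\,dm \]
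converges absolutely for any two such functions. Here the gradients are
Euclidean.

\begin{prop}\label{Correction}
Let $u_i\to u$ be a convergent sequence as in Theorem \ref{Compactness}. For
each eigenfunction $w$ of $O$ with eigenvalue $E_0$,
\[ \lim_{i\to\infty}~\frac{E_i-E_0}{t_i^4}\,N(u_i,w)~=~B(u,w). \]
\end{prop}

\begin{proof}
Write $t=t_i$. By (\ref{EHmetric}) and (\ref{Vanish}), $|dw|_{\tg_t}$ is
bounded uniformly in $t$. So $w$ is Lipschitz on $X$ and is a test function
for $q_t$. Conversely, $u_i$ is bounded and
$|du_i|^2_{g_0}\leq C\sum_j(1+t^2/r_j^2)$, so $u_i\in H^1(T)$. Subtracting the
two eigenvalue equations, we obtain
\begin{equation}\label{Exact}
  (E_i-E_0)\,N(u_i,w)~=~\int(g_t^{-1}-g_0^{-1})(du_i,dw)\,dm.
\end{equation}
Let $U_\delta=\{\min_jr_j<\delta\}$. Outside $U_\delta$ we have
\[ g_t^{-1}-g_0^{-1}~=~-g_0^{-1}(g_t-g_0)g_0^{-1}+O(t^6), \]
and $du_i\to du$ strongly in $L^2$. By Lemma \ref{MetricLimit}, the part of
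the integral (\ref{Exact}) outside $U_\delta$, divided by $t^4$, converges to
the corresponding part of $B(u,w)$. It remains to show that the part over
$U_\delta$, divided by $t^4$, tends to zero with $\delta$, uniformly in $i$.

Both $|du_i|_{\tg_t}$ and $|dw|_{\tg_t}$ are uniformly bounded. By the $L^2$
estimate in Proposition \ref{Gluing}, the contribution of
$g_t^{-1}-\tg_t^{-1}$ is at most $Ct^4m(U_\delta)^{1/2}$. Next, write
$\tg_t^{-1}-g_0^{-1}=\sum D_j$, where $D_j$ is the block in the variables
$(z_j,z_{j+1})$. Where $r_j\geq r_0$ we have $D_j=O(t^4)$. Where
$r_j\leq r_0$, the metric $\tg_t$ equals $ag_0$ on each of $L$ and $L^\perp$,
with $a=(s/R)^{\pm1}$. In both cases $a(a^{-1}-1)^2=(R-s)^2/(Rs)$. Hence the
vector $D_j\,dw$ satisfies
\[ |D_j\,dw|^2_{\tg_t}~=~\frac{(R-s)^2}{Rs}\,|\nabla_jw|^2_{g_0}
   ~\leq~\frac{Ct^8}{R^3}~\leq~\frac{Ct^8}{r_j^6}, \]
where we used $R-s\leq t^4/R$ and (\ref{Vanish}). Therefore
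$|D_j(du_i,dw)|\leq Ct^4r_j^{-3}$. Since $\Sigma_j$ has real codimension
four, $r_j^{-3}$ is integrable, and the claim follows.
\end{proof}

\subsection{Evaluation on a product of elliptic curves}

Suppose now that $T=T_1\times\cdots\times T_n$, also when $n=2$. Let
$\Lambda_j^*$ be the set of $k\in\R^2$ with $k\cdot\Lambda_j\subset2\pi\Z$.

\begin{ass}\label{Generic}
The lattices $\Lambda_j^*$ have bases whose Gram matrices $Q_j$ have
determinant $1$, and the $3n$ entries of $Q_1,\dots,Q_n$ on or above the
diagonal are linearly independent over $\mathbb{Q}$.
\end{ass}

Such lattices exist. Indeed, the $n$-tuples of positive matrices of
determinant $1$ form a connected analytic submanifold of $\R^{3n}$ that lies
in no hyperplane. Under this assumption all the $V_j$ have the same value
$V$.

\begin{prop}\label{Split}
Under Assumption \ref{Generic}, each eigenspace of $O$ has dimension at most
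two. On an eigenspace of dimension two, $B$ is not a multiple of $N$.
\end{prop}

\begin{proof}
If $k_j,l_j\in\Lambda_j^*$ and $\sum|k_j|^2=\sum|l_j|^2$, then the assumption
forces $l_j=\pm k_j$ for all $j$. So each eigenspace of $T$ is determined by
one vector $(k_1,\dots,k_n)$, and it is spanned by the products $\prod f_j$
in which $f_j$ is either $\cos(k_j\cdot z_j)$ or $\sin(k_j\cdot z_j)$. Put
$p_j=1$ in the first case and $p_j=-1$ in the second, and put
$\varepsilon_j=\cos(k_j\cdot c_j)=\pm1$. The involution $\alpha_j$ multiplies
the product by $\varepsilon_jp_jp_{j+1}$. Exactly two sequences of signs, $p$
and $-p$, make all of these factors equal to $1$. Thus the eigenspace of $O$
has dimension at most two. If it has dimension two, then no $k_j$ is zero,
and it is spanned by the two corresponding products $u^+$ and $u^-$.

Let $u=\prod f_j$ be one of these. Integrating out the other variables gives
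\[ \frac{B(u,u)}{N(u,u)}=\sum_{j=1}^{n-1}\beta_j,\qquad
   \beta_j=-\frac{\int H(G_j)(\nabla v,\nabla v)}{\int v^2},\qquad
   v=f_jf_{j+1}, \]
where the integrals are over $T_j\times T_{j+1}$. On this torus, use a
coordinate $\xi$ whose origin is a fixed point of $\alpha_j$. The fixed points
are then the points of order at most two. Each factor of $v$ has parity
$p_{j+1}$ about the origin, and so, up to a constant factor,
\[ v=\cos(\ell'\cdot\xi)+p_{j+1}\cos(\ell\cdot\xi),\qquad
   \ell=(k_j,k_{j+1}),\quad \ell'=(k_j,-k_{j+1}). \]
With this normalization $\int v^2=V$. Writing $H=H(G_j)$, we have
\begin{align*}
 H(\nabla v,\nabla v)~=~&\tfrac12H(\ell,\ell)\big(1-\cos(2\ell\cdot\xi)\big)
   +\tfrac12H(\ell',\ell')\big(1-\cos(2\ell'\cdot\xi)\big)\\
 &+p_{j+1}H(\ell,\ell')\big(\cos((\ell-\ell')\cdot\xi)
   -\cos((\ell+\ell')\cdot\xi)\big).
\end{align*}
Because $\nabla v\otimes\nabla v$ vanishes to second order at the poles of
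$G_j$, two integrations by parts produce no boundary terms there. We may
therefore evaluate the integral in the sense of distributions. Constants pair
to zero with $H$. If $q\neq0$ is twice a vector of the dual lattice, then
(\ref{Green}) gives $\int G_j\cos(q\cdot\xi)=-32\pi^2/|q|^2$. Hence, for
constant vectors $b$ and $b'$,
\[ \big\langle H(b,b'),\,\cos(q\cdot\xi)\big\rangle
   ~=~8\pi^2\,(P_qb)\cdot(P_qb'), \]
where $P_q$ is the orthogonal projection onto the complex line through $q$.
Each of the first two terms contributes $-4\pi^2|\ell|^2$. Since
$\ell-\ell'=(0,2k_{j+1})$ and $\ell+\ell'=(2k_j,0)$, the third contributes
$-8\pi^2p_{j+1}|\ell|^2$. Thus
\[ \beta_j~=~\frac{8\pi^2}{V}\,(1+p_{j+1})\big(|k_j|^2+|k_{j+1}|^2\big). \]
It follows that
\[ \frac{B(u^+,u^+)}{N(u^+,u^+)}-\frac{B(u^-,u^-)}{N(u^-,u^-)}
   ~=~\frac{16\pi^2}{V}\sum_{j=1}^{n-1}p_{j+1}\big(|k_j|^2+|k_{j+1}|^2\big). \]
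The sum is an integer combination of the $|k_j|^2$ in which $|k_1|^2$ has
coefficient $\pm1$. By Assumption \ref{Generic}, it is not zero.
\end{proof}

\section{Generic simplicity for Ricci-flat metrics}\label{SecSimple}

\subsection{Simplicity along the degeneration}

\begin{prop}\label{Path}
Suppose that $O$ has simple spectrum, or that Assumption \ref{Generic} holds.
Then $g_t$ has simple spectrum for all but countably many $t\in(0,t_0]$.
\end{prop}

\begin{proof}
Two analytic functions that are not identical agree on at most a countable
set. So it is enough to exclude two orthonormal branches $u_t$ and $u_t'$
that have the same eigenvalue $E_t$ for all $t$. By Theorem \ref{Main}, such
an $E_t$ has a finite limit $E_0$. By Theorem \ref{Compactness}, along some
sequence $t_i\to0$ the two branches converge to orthonormal eigenfunctions
$u$ and $u'$ of $O$ with eigenvalue $E_0$. This is impossible if $O$ has
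simple spectrum.

Under Assumption \ref{Generic}, $u$ and $u'$ span the eigenspace. Proposition
\ref{Correction} with $w=u$ shows that $t_i^{-4}(E_{t_i}-E_0)$ has a finite
limit $\beta$. Applying it again to both branches, we find that
$B(u,w)=\beta N(u,w)$ and $B(u',w)=\beta N(u',w)$ for every $w$ in the
eigenspace. This contradicts Proposition \ref{Split}.
\end{proof}

\subsection{From one metric to almost all}\label{SecModuli}

Let $\M$ be a connected topological space whose points determine isometry
classes of metrics on a closed manifold. A \emph{chart} at a point of $\M$ is
a continuous map from an open Euclidean ball into $\M$, whose image is a
neighborhood of the point, and along which the metrics can be represented by
a real-analytic map into the $C^1$ metrics. A property holds for \emph{almost
every} point of $\M$ if, in every chart, it fails only on a set of Lebesgue
measure zero. The following principle is essentially that of \cite{HJpoly}.

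\begin{lem}\label{Spread}
Suppose that $\M$ has a chart at each point. If one point of $\M$ has simple
spectrum, then almost every point does.
\end{lem}

\begin{proof}
Suppose that a chart contains a parameter $b$ with simple spectrum. Along
each segment through $b$ the eigenvalues form analytic branches \cite{Kato},
and these are distinct at $b$. So the segment contains only countably many
parameters with a multiple eigenvalue. The set of all such parameters is a
countable union of closed sets. By integrating in polar coordinates about
$b$, we see that it has measure zero. In particular, its complement is dense
in the ball.

It follows that the closure in $\M$ of the set of points with simple spectrum
is open. Being closed and nonempty, it is all of $\M$. Hence every chart
contains a parameter with simple spectrum, and the first paragraph applies.
\end{proof}

Consider the moduli space of Ricci-flat K\"ahler metrics of unit volume on a
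simply connected closed manifold, with the complex structure allowed to vary.
The deformations of the complex structure are unobstructed
\cite{Tia,Tod}. By Koiso's theorem \cite{Koi}, \cite[Ch.~12]{Bes}, the nearby
Einstein metrics in an Ebin slice through such a metric are then again
Ricci-flat and K\"ahler, and they form a finite-dimensional real-analytic
manifold. This provides a chart at each point. Rescaling a metric does not
affect simplicity.

\begin{proof}[Proof of Theorem \ref{CY}]
Choose the lattices as in Assumption \ref{Generic}, and combine Lemma
\ref{Holonomy}, Proposition \ref{Path} and Lemma \ref{Spread}.
\end{proof}

\subsection{K3 surfaces}

We recall the following facts from \cite[Ch.~12]{Bes} and \cite{Huy}. Every
Ricci-flat metric on the K3 manifold is hyperk\"ahler, and the moduli space of
those of unit volume is connected. The period map sends a metric to its space
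of self-dual harmonic forms. On Koiso's charts it is a local diffeomorphism to
the Grassmannian of positive $3$-planes in $H^2(X,\R)$. It is real-analytic,
since harmonic forms depend analytically on the metric. The moduli space of
primitively polarized K3 surfaces of a given degree is also connected. It is
locally parametrized by the positive $3$-planes that contain the polarization,
and so it too has a chart at each point. In degree four, the smooth quartics
form a Zariski open subset.

\begin{proof}[Proof of Theorem \ref{K3}]
By Lemma \ref{Spread}, it suffices to find, for each $a$, one polarized K3
surface of degree $4a$ whose Ricci-flat metric has simple spectrum.

Let $\varpi$ be a symplectic form on $\R^4$ that is integral of type $(1,a)$
on $\Z^4$. The Euclidean metrics compatible with $\varpi$ form a connected
analytic manifold. If $k$ and $l$ are covectors with $k\neq\pm l$, then
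$|k|^2-|l|^2$ does not vanish identically on this manifold. To see this,
choose $v_1$ with $k(v_1)^2\neq l(v_1)^2$ and extend it to a symplectic basis
$v_1,v_1',v_2,v_2'$. Declare $\tau v_1,\tau^{-1}v_1',v_2,v_2'$ to be
orthonormal, and let $\tau\to\infty$. We may therefore choose a compatible
metric for which two vectors of the dual lattice have equal length only if
they agree up to sign. The even eigenfunctions of $T=\R^4/\Z^4$ are the
functions $\cos(k\cdot z)$, and so $O=T/\{\pm1\}$ has simple spectrum.

Identify $\R^4$ isometrically with $\C^2$ in such a way that
$\varpi=\mathrm{Re}\,(dz_1\wedge dz_2)$. By Proposition \ref{Path}, some $g_t$
has simple spectrum. The form $\mathrm{Re}\,\Omega$ is parallel for $g_t$.
After a hyperk\"ahler rotation, $2\,\mathrm{Re}\,\Omega$ is the K\"ahler form
of a constant multiple of $g_t$. Its class is the image of $[\varpi]$ under
the natural map $H^2(T,\Z)\to H^2(X,\Z)$. This map is a primitive embedding
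that doubles the intersection form \cite[Ch.~3 and 14]{Huy}. Since $[\varpi]$
is primitive and has square $2a$, we obtain a primitive polarization of degree
$4a$.
\end{proof}

\subsection{Ricci-flat manifolds of each dimension}

\begin{proof}[Proof of Corollary \ref{Dimensions}]
Let $n\geq2$, impose Assumption \ref{Generic}, and choose $t$ so that $g_t$
has simple spectrum. This settles $d=2n$.

For $d=2n+1$, choose points $a_j\in T_j$ of order two with $a_j\neq c_j$, and
define
\[ \iota(z)~=~\big((-1)^{n+1}z_1+a_1,~z_2+a_2,~\dots,~z_n+a_n\big). \]
This involution commutes with $\Gamma$. It lifts to $X$ and preserves $\tom_t$,
and so it preserves $g_t$ by Calabi's uniqueness theorem. If
$\gamma\in\Gamma$, then the number of variables reversed by $\iota\gamma$ is
congruent to $n+1$ modulo $2$. Some $z_j$ is therefore not reversed, and it is
translated by $a_j$ or by $a_j+c_j$. Hence $\iota$ acts freely on $O$ and on
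$X$. The quotient of $X\times(\R/2\pi\rho\Z)$ by
$(p,\theta)\mapsto(\iota p,-\theta)$ is then a closed Ricci-flat manifold.
Each eigenfunction $u_k$ of $X$ is even or odd under $\iota$. The quotient has
the eigenfunctions $u_k\cos(l\theta/\rho)$ with $u_k$ even and $l\geq0$, and
$u_k\sin(l\theta/\rho)$ with $u_k$ odd and $l\geq1$. Each pair $(k,l)$ occurs
at most once, and the numbers $E_k+l^2/\rho^2$ are distinct for all but
countably many $\rho$.

If $d\leq3$, a Ricci-flat manifold is flat, and so it is the quotient of a
flat torus by a free action of a finite group $F$ in which only the identity
is a translation. No element of $F$ has linear part $-1$, since it would have
a fixed point. So there is a vector $k\neq0$ in the dual lattice that no
nontrivial element of $F$ sends to $\pm k$. The averages over $F$ of
$e^{ik\cdot x}$ and $e^{-ik\cdot x}$ are then linearly independent
eigenfunctions with the same eigenvalue.
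\end{proof}

\appendix

\section{The gluing estimates}\label{AppGluing}

In this appendix, norms, traces and Laplacians refer to $\tg_t$ unless
otherwise indicated. We put $\tr\eta=n\,\eta\wedge\tom_t^{n-1}/\tom_t^n$, so
that $\tr\ddc\varphi=-\frac14\Delta\varphi$.

The metrics $t^{-2}\tg_t$ are locally products whose factors are pieces of
$(Y,g_1^Y)$ or are nearly flat. They therefore have uniformly bounded
geometry. Let $\|\cdot\|_*$ be the H\"older norm at scale $t$: the supremum
norm plus $t^{1/2}$ times the $C^{1/2}$ seminorm, the latter taken over
distances less than a small fixed multiple of $t$. By (\ref{EHdot}) and
(\ref{EHtail}), $\|t\,\partial_t\tom_t\|_*\leq C$.

The local product structure gives
$\tom_t^n=\prod_j(1+e_j)\,\omega_0^n$. Here $e_j$ is a smooth function of
$(t^4,z_j,z_{j+1})$ that vanishes at $t=0$ and is supported where
$r_0\leq r_j\leq2r_0$. It follows that the Ricci curvature of $\tg_t$ is
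$O(t^4)$ and that its volume converges to that of $O$. Its diameter is
bounded, because by (\ref{EHmetric}) the radial rays in the Eguchi--Hanson
factors are no longer than they are for $g_0$. Thus Lemma \ref{Heat} applies
to $\tg_t$. Define
\[ b_t=\frac{\int\tom_t^n}{\int\omega_0^n},\qquad
   e=\frac{b_t}{\prod_j(1+e_j)}-1. \]
Then $b_t$ is a smooth function of $t^4$, we have $\int e\,\tom_t^n=0$, and
\begin{equation}\label{Error}
  \|e\|_*+\|t\,\partial_te\|_*~\leq~Ct^4.
\end{equation}

\begin{lem}\label{Linear}
For all $\varphi\in C^{2,1/2}(X)$, we have
$\|\ddc\varphi\|_*\leq Ct^{-1}\|\tr\ddc\varphi\|_*$.
\end{lem}

\begin{proof}
By Lemma \ref{Heat}(a), the oscillation of $\varphi$ on a ball of radius $t$
is at most $Ct\sup|\Delta\varphi|$. The Schauder estimate on such balls
bounds $\|\ddc\varphi\|_*$ by a constant times the sum of
$\|\Delta\varphi\|_*$ and $t^{-2}$ times the largest such oscillation.
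\end{proof}

\begin{proof}[Proof of Proposition \ref{Gluing}]
With $\eta=\ddc\varphi$, the equation $(\tom_t+\eta)^n=b_t\,\omega_0^n$ reads
\begin{equation}\label{MA}
  \tr\eta+Q(\eta)=e,\qquad
  Q(\eta)=\sum_{k=2}^n\binom nk\frac{\eta^k\wedge\tom_t^{n-k}}{\tom_t^n}.
\end{equation}
By Stokes' theorem $Q(\eta)$ has mean zero. On the unit ball of
$\|\cdot\|_*$,
\[ \|Q(\eta)-Q(\eta')\|_*~\leq~C(\|\eta\|_*+\|\eta'\|_*)\,\|\eta-\eta'\|_*. \]
For $f\in C^{1/2}(X)$ of mean zero, let $Kf=\ddc\varphi$, where
$\tr\ddc\varphi=f$. By Lemma \ref{Linear}, $K$ has norm at most $Ct^{-1}$. By
(\ref{Error}), the map $f\mapsto e-Q(Kf)$ has Lipschitz constant at most
$Ct^2$ on the ball $\|f\|_*\leq2\|e\|_*$. For small $t$ it is a contraction
of this ball. Its fixed point gives a solution $\eta=\ddc\varphi_t$ with
\begin{equation}\label{Solution}
  \|\eta\|_*\leq Ct^3,\qquad \|\tr\eta-e\|_*\leq Ct^6.
\end{equation}
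The form $\omega_t=\tom_t+\eta$ is positive, and it is smooth by elliptic
regularity. It is Ricci-flat because its volume form is a multiple of
$\Omega\wedge\bar\Omega$. The bounds on diameter and volume pass from $\tg_t$
to $g_t$. The identity $\int\eta^2\wedge\tom_t^{n-2}=0$ shows that
$\|\eta\|_{L^2}$ is a constant multiple of $\|\tr\eta\|_{L^2}$, and this is
$O(t^4)$.

Normalize $\varphi_t$ by $\int\varphi_t\,dm=0$. For $t>0$, the form $\tom_t$ is
a real-analytic function of $t$ with values in $C^{1/2}$. Hence so is the map
\[ (t,\varphi)~\longmapsto~(\tom_t+\ddc\varphi)^n/\omega_0^n-b_t, \]
defined on the functions of $dm$-mean zero in $C^{2,1/2}$ and taking values in
those of $C^{1/2}$. Its derivative in $\varphi$ at a solution is a multiple of
the Laplacian of $g_t$, which is invertible on these spaces. The analytic
implicit function theorem and Calabi's uniqueness theorem show that
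$\varphi_t$ is real-analytic in $t$.

Finally, apply $t\,\partial_t$ to (\ref{MA}). Each term in which the derivative
falls on $\tom_t$ contains a factor of $\eta$, and so
\[ \|\tr(t\dot\eta)\|_*~\leq~\|t\dot e\|_*+C\|\eta\|_*\big(1+\|t\dot\eta\|_*\big)
   ~\leq~Ct^3\big(1+\|t\dot\eta\|_*\big). \]
Since $\dot\eta=\ddc\dot\varphi_t$, Lemma \ref{Linear} gives
$\|t\dot\eta\|_*\leq Ct^2(1+\|t\dot\eta\|_*)$. For small $t$ this implies
$\|t\dot\eta\|_*\leq Ct^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{MetricLimit}]
Let $\Psi=-\sum_j\chi(r_j)/(2r_j^2)$, so that $G-\Psi$ is smooth on $T$. By
(\ref{EHtail}), on compact subsets of $T\setminus\Sigma$ we have the smooth
convergence
\[ t^{-4}(\tom_t-\omega_0)\to\ddc\Psi,\qquad
   t^{-4}e\to\text{const}+\tfrac14\Delta_{g_0}\Psi. \]
By (\ref{Solution}) and Lemma \ref{Heat}(a), the functions $t^{-4}\varphi_t$
and their gradients are uniformly bounded. Let $\varphi$ be a locally uniform
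limit of $t^{-4}\varphi_t$ along a sequence. By (\ref{Solution}),
$\Delta_{g_0}(\varphi+\Psi)$ is constant on $T\setminus\Sigma$. Thus
$\varphi+\Psi-G$ is bounded and has constant Laplacian off $\Sigma$. It
extends smoothly to $T$, and so it is constant. It follows that
$t^{-4}(\omega_t-\omega_0)\to\ddc G$ in the sense of distributions on
$T\setminus\Sigma$. By Proposition \ref{Gluing} this family is bounded in
$L^2$ on compact sets, and hence it converges weakly in $L^2$ there.
\end{proof}

\end{document}
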